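\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mint}{{\int\hspace{-0.38cm}-}}
\newcommand{\mr}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Gradient continuity for the $p(x)$-Laplacian]{Gradient continuity for the $p(x)$-Laplacian under sharp conditions on the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that solutions of the $p(x)$-Laplace system have a continuous gradient if the exponent is Dini continuous, or if its gradient belongs to the Lorentz space $L^{n,1}$. Earlier results required an extra logarithm in both conditions. The new conditions are optimal among concave moduli of continuity and among Lorentz spaces, respectively.
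\end{abstract}

\maketitle

\section{\bf Introduction}
\label{sec1}

We study the interior continuity of the gradient of solutions to the \emph{$p(x)$-Laplace system}
\begin{equation}\label{eq}
-\dv\left(a(x)|Du|^{p(x)-2}Du\right)=f-\dv G \quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\mr^n$ is open, $n\ge2$, and $u:\Omega\to\mr^N$ with $N\ge1$. The exponent and the coefficient satisfy
\begin{equation}\label{bounds}
1<\gamma_1\le p(x)\le\gamma_2<\infty,\qquad 0<\nu\le a(x)\le L<\infty.
\end{equation}
The question is how regular $p(\cdot)$ has to be for $Du$ to be continuous.

When $p$ is constant, the borderline conditions on the other data are well understood. For linear equations, Dini continuity of the coefficients gives $C^1$ solutions \cite{HW}, and so does Dini mean oscillation \cite{DK}, while mere continuity does not \cite{JMV}. For the $p$-Laplace system, Uhlenbeck \cite{Uhl} proved the H\"older continuity of $Du$ in the homogeneous case. Kuusi and Mingione \cite{KM} proved that $Du$ is continuous if $a$ is Dini continuous and $f\in L^{n,1}$, a nonlinear version of a theorem of Stein \cite{Ste}. Data in divergence form are treated in \cite{BCDKS}.

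Variable exponents were introduced by Zhikov \cite{Zh} and appear in models of electrorheological fluids \cite{Ru}. If $p(\cdot)$ is H\"older continuous, then so is the gradient of a minimizer of the $p(x)$-energy \cite{CM,AM}. Byun, Lee, Oh and Park \cite{BLOP} proved the same for the thin obstacle problem. In the borderline case, Ok \cite{Ok} showed that $Du$ is continuous if $G=0$, $a$ is Dini continuous, $f\in L^{n,1}$, and the modulus of continuity $\omega$ of $p(\cdot)$ satisfies
\begin{equation}\label{logDini}
\int_0\omega(r)\log\frac1r\,\frac{dr}{r}<\infty.
\end{equation}
A condition of this type appears already in \cite{BH}, and versions for the mean oscillation are given in \cite{HLO}. Baroni \cite{Bar} proved gradient continuity for the homogeneous system when $Da\in L^{n,1}$ and
\begin{equation}\label{logLorentz}
Dp\in L^{n,1}\log L.
\end{equation}
In these results the exponent has to be better than the coefficient by one logarithm. To our knowledge, it has not been known whether this loss is real.

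We show that it is not. By Theorem \ref{main}, $Du$ is continuous under either of the assumptions
\begin{equation}\label{new}
\int_0\omega(r)\,\frac{dr}{r}<\infty\qquad\text{or}\qquad Dp\in L^{n,1}_{\loc}(\Omega).
\end{equation}
Here $f\in L^{n,1}_{\loc}$, and each of $a$ and $G$ may satisfy either condition in \eqref{new}. It is also enough that the nondecreasing function $\omega$ bounds the mean oscillation. The first condition admits $\omega(r)=|\log r|^{-3/2}$, which violates \eqref{logDini}. The second admits $p(x)=2+1/\log|\log|x||$ near the origin, which is not even log-H\"older continuous. Both conditions are optimal. By Theorem \ref{sharp}, for every concave modulus that fails the Dini condition there is an exponent with that modulus, and with $Dp\in L^{n,s}$ for all $s>1$, for which a scalar solution of the homogeneous equation is not locally Lipschitz.

Our starting point is the scheme of \cite{BLOP}, which goes back to \cite{CM,AM}. One freezes the exponent on a small ball, compares with a solution of the frozen problem, controls the logarithmic error by higher integrability, and iterates. We change it in two places.

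First, the relative error on a ball $B_r$ is of order $\omega(r)\log m$, where $m$ is the mean size of the gradient. The usual bound $\log m\le c\log(1/r)$ leads to \eqref{logDini}. We keep the factor $\log m$. If $M$ is the largest value of $m$ along finitely many shrinking balls, summing the errors gives $M\le CM^{c\delta}$, where $\delta$ is a tail of the Dini integral. This bounds $M$ once $\delta$ is small.

Second, the usual higher integrability of $Du$ relies on log-H\"older continuity, or on a substitute such as the Muckenhoupt condition of \cite{ABD}. We use instead the higher integrability of the comparison map, which comes from solving the frozen problem inside a well chosen sphere. This use of spheres is borrowed from the theory of $(p,q)$-growth \cite{FM,BS}. The scales at which no comparison is possible are skipped. Each costs a constant factor, and there are at most $c\delta(1+\log M)$ of them. The exit time arguments follow \cite{KM}, and the treatment of $G$ is in the spirit of \cite{BCDKS}.

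Section \ref{sec2} contains notation, the oscillation conditions and auxiliary lemmas. We prove that the gradient is locally bounded in Section \ref{sec3} and that it is continuous in Section \ref{sec4}. The counterexample is given in Section \ref{sec5}.

\section{\bf Preliminaries}
\label{sec2}

The following notation is used throughout.

\begin{enumerate}
\item $B_r(x)$ is the open ball of radius $r$ centered at $x$. Balls written without a center in the same formula are concentric.
\item For a ball $B$ and $s\ge1$,
\[
(g)_B:=\mint_B g\,dx,\qquad \|g\|_{s,B}:=\left(\mint_B|g|^s\,dx\right)^{1/s},\qquad E(g;B):=\|g-(g)_B\|_{2,B}.
\]
If $B'\subset B$, then $E(g;B')$ and $|(g)_{B'}-(g)_B|$ are at most $(|B|/|B'|)^{1/2}E(g;B)$.
\item For $q>1$ and $\xi\in\mr^{N\times n}$, we put $A_q(\xi):=|\xi|^{q-2}\xi$ and $V_q(\xi):=|\xi|^{(q-2)/2}\xi$. The letter $q$ denotes a constant exponent, while $A_p$ and $V_p$ stand for $A_{p(x)}$ and $V_{p(x)}$. A map $v\in W^{1,q}$ is \emph{$q$-harmonic} if $\dv A_q(Dv)=0$.
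\end{enumerate}

Unless stated otherwise, constants $c$ depend only on $n,N,\gamma_1,\gamma_2,\nu,L$ and may change at each occurrence.

\subsection{Function spaces}

The space $L^{p(\cdot)}$ consists of the measurable $g$ with $\int|g|^{p(x)}dx<\infty$, and carries the Luxemburg norm. It is reflexive, its dual is $L^{p'(\cdot)}$, and $C_0^\infty$ is dense in it \cite{DHHR}. Let $u\in W^{1,1}_{\loc}(\Omega;\mr^N)$ with $Du\in L^{p(\cdot)}_{\loc}$. We call $u$ a \emph{weak solution} if \eqref{eq} holds in the sense of distributions. When $f=0$, we call $u$ an \emph{energy solution} if
\begin{equation}\label{weak}
\int_\Omega\left(aA_p(Du)-G\right)\cdot D\varphi\,dx=0
\end{equation}
for all compactly supported $\varphi\in W^{1,1}(\Omega;\mr^N)$ with $D\varphi\in L^{p(\cdot)}$. The two notions will turn out to coincide under our assumptions.

Let $g^*$ be the decreasing rearrangement of $|g|$ and $g^{**}(\sigma):=\sigma^{-1}\int_0^\sigma g^*$. The Lorentz space $L^{n,s}$ is defined by
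\[
\|g\|_{L^{n,s}}^s:=\int_0^\infty\left(\sigma^{1/n}g^*(\sigma)\right)^s\frac{d\sigma}{\sigma}<\infty .
\]

For $g\in L^1_{\loc}(\Omega)$, a ball $B\Subset\Omega$ and $t,\lambda\ge1$, we set
\[
\omega_t(g;B):=\|g-(g)_B\|_{t,B},\qquad
\omega_{t,\lambda}(g;B):=\min\left\{1,\ \big\|e^{\lambda|g-(g)_B|}-1\big\|_{t,B}\right\}.
\]
Note that $\omega_{t,\lambda}$ is nondecreasing in $\lambda$. We consider two conditions, each required for every $t\ge1$ and every compact $K\subset\Omega$:
\begin{gather}
\lim_{i_0\to\infty}\ \sup_{x\in K}\ \sum_{i\ge i_0}\omega_t(g;B_{2^{-i}}(x))=0,\tag{D}\label{D}\\
\lim_{i_0\to\infty}\ \sup_{x\in K}\ \sup_{\lambda\ge1}\ \frac1\lambda\sum_{i\ge i_0}\omega_{t,\lambda}(g;B_{2^{-i}}(x))=0.\tag{E}\label{E}
\end{gather}
Taking $\lambda=1$ shows that \eqref{E} implies \eqref{D}. Under \eqref{D} the averages $(g)_{B_{2^{-i}}(x)}$ converge locally uniformly. So $g$ has a continuous representative, which we always use.

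\begin{lemma}\label{classes}
A scalar or vector valued function $g$ satisfies \eqref{E} in each of the following cases.
\begin{enumerate}
\item[(a)] There is a nondecreasing $\omega$ with $\int_0\omega(r)\,dr/r<\infty$ such that $\omega_1(g;B_r)\le\omega(r)$ for all balls $B_r\Subset\Omega$. This includes Dini continuous functions.
\item[(b)] $g\in W^{1,1}_{\loc}(\Omega)$ and $Dg\in L^{n,1}_{\loc}(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof constants also depend on $t$.

(a) For a small ball $B=B_r(x)$ with $x\in K$, the John--Nirenberg inequality \cite{JN} gives
\[
|\{y\in B:|g(y)-(g)_B|>s\}|\le c|B|\exp\left(-\frac{s}{c\,\omega(\sqrt n\,r)}\right).
\]
If $\lambda\omega(\sqrt n\,r)$ is below a small constant, this and $e^s-1\le se^s$ yield $\omega_{t,\lambda}(g;B)\le c\lambda\omega(\sqrt n\,r)$. Otherwise the same bound holds because $\omega_{t,\lambda}\le1$. Summing over dyadic radii gives \eqref{E}.

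(b) Fix $x\in K$ and a large $i_0$, and write $B^i:=B_{2^{-i}}(x)$. Put
\[
h:=|Dg|\chi_{B^{i_0}},\qquad e_j:=2^{-j}h^{**}(|B^j|),\qquad S_{i,l}:=\sum_{j=i}^le_j .
\]
By Fubini's theorem,
\[
\sum_{j\ge i_0}e_j\le c\int_0^\infty\sigma^{1/n-1}h^{**}(\sigma)\,d\sigma\le c\|h\|_{L^{n,1}},
\]
and the right side tends to zero as $i_0\to\infty$, uniformly for $x\in K$. So it suffices to show that
\begin{equation}\label{Lor}
\sum_{i\ge i_0}\omega_{t,\lambda}(g;B^i)\le c\lambda\sum_{j\ge i_0}e_j .
\end{equation}

Let $l\ge i\ge i_0$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. Splitting the Riesz potential as in \cite{Hed}, we have for almost every $y\in B^i$
\begin{align*}
|g(y)-(g)_{B^i}|&\le c\int_{B^i}\frac{h(z)}{|y-z|^{n-1}}\,dz\le c\sum_{j\ge i-1}2^{-j}\mint_{B_{2^{-j}}(y)}h\,dz\\
&\le cS_{i,l}+c2^{-l}\mathcal Mh(y).
\end{align*}
Since $(\mathcal Mh)^*\le ch^{**}$ \cite[Chapter 3, Theorem 3.8]{BeS}, we have $2^{-l}\mathcal Mh\le ce_l$ outside a set of measure at most $|B^l|$. Hence
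\[
|\{y\in B^i:|g(y)-(g)_{B^i}|>c_0S_{i,l}\}|\le2^{-n(l-i)}|B^i|\qquad(l\ge i).
\]
We divide $B^i$ according to the first $l$ with $|g-(g)_{B^i}|\le c_0S_{i,l}$ and obtain
\begin{equation}\label{Lor2}
\omega_{t,\lambda}(g;B^i)\le c\sum_{l\ge i}2^{-n(l-i)/t}\left(e^{c_0\lambda S_{i,l}}-1\right).
\end{equation}

Call $i$ \emph{good} if $c_0\lambda S_{i,l}\le\frac{n\log2}{2t}(l-i+1)$ for all $l\ge i$, and \emph{bad} otherwise. For good $i$, \eqref{Lor2} gives
\[
\omega_{t,\lambda}(g;B^i)\le c\lambda\sum_{l\ge i}2^{-\frac{n(l-i)}{2t}}S_{i,l}\le c\lambda\sum_{j\ge i}2^{-\frac{n(j-i)}{2t}}e_j .
\]
The sum over all good $i$ is therefore at most $c\lambda\sum_je_j$. Every bad $i$ is the left end of an interval $[i,l]$ with $l-i+1\le c\lambda S_{i,l}$. Selecting such intervals from left to right, we cover the bad indices by disjoint ones. So there are at most $c\lambda\sum_je_j$ bad indices. Each contributes at most $1$, and \eqref{Lor} follows.
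\end{proof}

\subsection{Auxiliary lemmas}

In this subsection $q\in[\gamma_1,\gamma_2]$, and all constants are independent of $q$. We recall the standard equivalences
\begin{equation}\label{mono}
(A_q(\xi)-A_q(\zeta))\cdot(\xi-\zeta)\approx|V_q(\xi)-V_q(\zeta)|^2\approx(|\xi|+|\zeta|)^{q-2}|\xi-\zeta|^2 ,
\end{equation}
and we set
\[
k:=\max\left\{2,\frac{\gamma_1}{\gamma_1-1}\right\},\qquad\theta:=1-\frac2k=\max\left\{0,\frac2{\gamma_1}-1\right\}.
\]

\begin{lemma}\label{alg}
Let $\xi,\zeta\in\mr^{N\times n}$, $W_1=V_q(\xi)$ and $W_2=V_q(\zeta)$.
\begin{enumerate}
\item[(a)] For $\vartheta\ge0$ and $\eta\in(0,1)$,
\[
\vartheta|\zeta|^{q-1}|\xi-\zeta|\le\eta|W_1-W_2|^2+c(\eta)(\vartheta^2+\vartheta^k)|\zeta|^q .
\]
\item[(b)] If $\varepsilon\in(0,1]$ and $Z\in\mr^{N\times n}$ satisfies $|Z|\ge\varepsilon$, then
\[
|\xi-\zeta|\le c\varepsilon^{-1}(1+|W_1|+|W_2|)^\theta\left(|W_1-W_2|+|W_1-Z|\right).
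\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $\zeta\ne0$. If $q\ge2$ or $|\xi-\zeta|\le|\zeta|$, then $|\zeta|^{q-2}|\xi-\zeta|^2\le c|W_1-W_2|^2$, and we use Young's inequality with exponent $2$. Otherwise $|\xi-\zeta|^q\le c|W_1-W_2|^2$, and we use it with exponents $q$ and $q'\in(2,k]$.

(b) Put $S=|W_1|+|W_2|$. By \eqref{mono}, $|\xi-\zeta|\le cS^{2/q-1}|W_1-W_2|$. This proves the claim if $q\le2$, or if $q>2$ and $S\ge\varepsilon/2$. In the remaining case $|\xi-\zeta|\le c$ and $|W_1-Z|\ge\varepsilon/2$.
\end{proof}

The regularity of the frozen system is used in the following form.

\begin{lemma}\label{decay}
\cite[Theorem 6.4]{DSV}
There is $\alpha=\alpha(n,N,\gamma_1,\gamma_2)\in(0,1)$ such that every $q$-harmonic $v\in W^{1,q}(B_\rho;\mr^N)$ satisfies
\[
E(V_q(Dv);B_s)\le c\left(\frac s\rho\right)^\alpha E(V_q(Dv);B_\rho)\qquad(0<s\le\rho).
\]
\end{lemma}

The next lemma provides a $q$-harmonic replacement with integrability above $q$ for a map with integrability below $q$.

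\begin{lemma}\label{sphere}
There is $\kappa=\kappa(n,N,\gamma_1,\gamma_2)\in(0,1)$ with $\gamma_1-\kappa>1$ and the following property. For every $w\in W^{1,q-\kappa}(B_r;\mr^N)$ there are $\rho\in(r/2,r)$ and a $q$-harmonic map $v\in W^{1,q+2\kappa}(B_\rho;\mr^N)$ such that $w-v\in W_0^{1,1}(B_\rho;\mr^N)$ and
\[
\|Dv\|_{q+2\kappa,B_\rho}\le c\|Dw\|_{q-\kappa,B_r}.
\]
\end{lemma}

\begin{proof}
We use two classical facts.

The first is higher integrability up to the boundary \cite[Theorem 6.8]{Giu}. There is $\kappa_0>0$ such that, if $q\le s\le q+\kappa_0$, $h\in W^{1,s}(B;\mr^N)$ and $v\in h+W_0^{1,q}(B;\mr^N)$ is $q$-harmonic in a ball $B$, then $\|Dv\|_{s,B}\le c\|Dh\|_{s,B}$. This follows from Gehring's lemma and the Caccioppoli and Sobolev--Poincar\'e inequalities, whose constants are uniform for $q\in[\gamma_1,\gamma_2]$.

The second is the embedding of $W^{1,s_1}(\partial B)$ into $W^{1-1/s_2,s_2}(\partial B)$, the trace space of $W^{1,s_2}(B)$, for $1<s_1\le s_2<ns_1/(n-1)$.

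Let $\kappa:=\min\{\kappa_0/2,\ (\gamma_1-1)/2,\ 1/(6n)\}$, $s_1:=q-\kappa$ and $s_2:=q+2\kappa$. Then $s_2/s_1\le1+1/(2n)$, so the second fact applies with uniform constants. By scaling we may take $r=1$. By Fubini's theorem there is $\rho\in(1/2,1)$ such that the trace of $w$ belongs to $W^{1,s_1}(\partial B_\rho)$ and its tangential gradient has $L^{s_1}$ norm at most $c\|Dw\|_{s_1,B_1}$. We subtract the mean of this trace, extend, and add the mean back. This gives $h\in W^{1,s_2}(B_\rho;\mr^N)$ with the same trace as $w$ and $\|Dh\|_{s_2,B_\rho}\le c\|Dw\|_{s_1,B_1}$. Take for $v$ the $q$-harmonic map with boundary values $h$.
\end{proof}

We also use the discrete Gronwall inequality: if nonnegative numbers satisfy $x_i\le X+\sum_{l\le j<i}\beta_jx_j$ for $l\le i\le h$, then $x_h\le X\exp\big(\sum_{l\le j<h}\beta_j\big)$.

\section{\bf Local boundedness of the gradient}
\label{sec3}

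In this section $f=0$, $G$ is locally bounded, and $u$ is an energy solution. With $\kappa$ from Lemma \ref{sphere}, we fix
\[
\delta_0:=\frac{\kappa}{2k+1},\qquad t:=\frac{(k+1)(\gamma_2+2)}{\kappa}.
\]
We work with $U:=V_p(Du)$, which is locally square integrable because $|U|^2=|Du|^{p(x)}$. For a ball $B\Subset\Omega$, $\varepsilon\in(0,1]$ and $\lambda\ge1$, we write
\begin{gather*}
m(B):=1+\|U\|_{2,B},\qquad E_\varepsilon(B):=E(U;B)+\left(\varepsilon-|(U)_B|\right)_+,\\
\sigma_{\lambda,\varepsilon}(B):=\omega_{t,\lambda}(p;B)+\omega_t(a;B)+\varepsilon^{-1}\omega_t(G;B).
\end{gather*}

\begin{lemma}[Comparison estimate]\label{comp}
Let $B_r\Subset\Omega$ and $q:=(p)_{B_r}$. Assume that
\begin{equation}\label{hyp}
\osc_{B_r}p\le\delta_0,\qquad\lambda\ge1+2\log m(B_r),
\end{equation}
and that $\omega_{t,\lambda}(p;B_r)<1$. Then there are $\rho\in(r/2,r)$ and a $q$-harmonic map $v$ in $B_\rho$ such that, for all $\varepsilon,\eta\in(0,1]$,
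\begin{equation}\label{compest}
\|U-V_q(Dv)\|_{2,B_\rho}\le\eta E_\varepsilon(B_r)+c\eta^{-1}\sigma_{\lambda,\varepsilon}(B_r)\,m(B_r).
\end{equation}
\end{lemma}

\begin{proof}
Write $m=m(B_r)$, $a_0=(a)_{B_r}$ and
\[
\mu:=m^{2/q},\qquad\ell:=|p-q|,\qquad b:=e^{\lambda\ell},\qquad d:=b-1+|a-a_0|.
\]
By the assumptions and \eqref{bounds},
\begin{equation}\label{b}
\begin{gathered}
\ell\le\delta_0,\qquad\mu^\ell\le b,\qquad\ell\le b-1,\qquad d\le cb,\qquad\|b\|_{t,B_r}\le2,\\
\|d\|_{t,B_r}\le\sigma_0:=\omega_{t,\lambda}(p;B_r)+\omega_t(a;B_r)\le c.
\end{gathered}
\end{equation}

\emph{Step 1: the comparison map.}
Let $T_0=|Du|/\mu$. Then $|U|^2=\mu^pT_0^p\ge m^2b^{-1}T_0^p$, and $p-(q-\kappa)\ge\kappa/2$. Where $T_0\ge b^{2/\kappa}$, it follows that $T_0^{q-\kappa}\le b^{-1}T_0^p\le|U|^2/m^2$. So in all of $B_r$,
\[
T_0^{q-\kappa}\le m^{-2}|U|^2+b^{2\gamma_2/\kappa}.
\]
As $t\ge2\gamma_2/\kappa$, this gives $\|Du\|_{q-\kappa,B_r}\le c\mu$. Let $\rho$ and $v$ be given by Lemma \ref{sphere} with $w=u$. Then
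\begin{equation}\label{T}
\|T\|_{q+2\kappa,B_\rho}\le c,\qquad\text{where }T:=|Dv|/\mu .
\end{equation}

\emph{Step 2: the error caused by freezing.}
At points where $Dv\ne0$, put
\[
\Theta:=\max\{T,1/T\},\qquad\vartheta:=a_0|Dv|^{q-p}-a,
\]
and put $\vartheta=0$ elsewhere. Thus $a_0A_q(Dv)-aA_p(Dv)=\vartheta A_p(Dv)$. For $|s|\le\ell$, \eqref{b} gives
\[
\big||Dv|^s-1\big|\le\mu^\ell\Theta^\ell-1\le(b-1)\Theta^\ell+\ell\,\Theta^\ell\log\Theta\le c(b-1)\Theta^{2\delta_0}.
\]
In particular $|\vartheta|\le cd\,\Theta^{2\delta_0}$. We also have $|Dv|^q=m^2T^q$ and $|Dv|^p\le m^2b\,T^q\Theta^{\delta_0}$. Since $(2k+1)\delta_0=\kappa<q$, the function
\[
\mathcal R:=(\vartheta^2+|\vartheta|^k)|Dv|^p+|V_p(Dv)-V_q(Dv)|^2
\]
satisfies
\[
\mathcal R\le cm^2d^2b^{k-1}T^q\Theta^\kappa\le cm^2d^2b^{k-1}(1+T^{q+\kappa}).
\]
The final bound also holds where $Dv=0$. The conjugate exponent of $(q+2\kappa)/(q+\kappa)$ is $(q+2\kappa)/\kappa\le t/(k+1)$. Hence H\"older's inequality, \eqref{b} and \eqref{T} yield
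\begin{equation}\label{R}
\mint_{B_\rho}\mathcal R\,dx\le cm^2\|d\|_{t,B_r}^2\|b\|_{t,B_r}^{k-1}\le c\sigma_0^2m^2 .
\end{equation}
Together with \eqref{T}, this also shows that $\|V_p(Dv)\|_{2,B_\rho}\le cm$.

\emph{Step 3: testing the two systems.}
Let $\varphi=u-v$ in $B_\rho$, extended by zero. Since $p\le q+2\kappa$ in $B_r$, we have $D\varphi\in L^{p(\cdot)}$, so $\varphi$ is admissible in \eqref{weak}.

It is also admissible in the system for $v$. Indeed, $\varphi\in W_0^{1,q-\delta_0}(B_\rho;\mr^N)$ and $A_q(Dv)\in L^{(q+2\kappa)/(q-1)}$, and the conjugate of the last exponent is
\[
\frac{q+2\kappa}{1+2\kappa}=q-\frac{2\kappa(q-1)}{1+2\kappa}\le q-\delta_0,
\]
because $\delta_0\le\kappa(\gamma_1-1)/2$.

Subtracting the two identities, we get
\[
\int_{B_\rho}a\left(A_p(Du)-A_p(Dv)\right)\cdot D\varphi\,dx=\int_{B_\rho}\left(\vartheta A_p(Dv)+G-(G)_{B_r}\right)\cdot D\varphi\,dx .
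\]
Set $Y:=\|U-V_p(Dv)\|_{2,B_\rho}$. We apply \eqref{mono} and Lemma \ref{alg}(a) at each point with the exponent $p(x)$, absorb the small term, and use \eqref{R}. The result is
\begin{equation}\label{Y}
Y^2\le c\sigma_0^2m^2+c\mint_{B_\rho}|G-(G)_{B_r}|\,|Du-Dv|\,dx .
\end{equation}

Choose $Z$ with $|Z|\ge\varepsilon$ and $|Z-(U)_{B_r}|=(\varepsilon-|(U)_{B_r}|)_+$. Then $\|U-Z\|_{2,B_\rho}\le cE_\varepsilon(B_r)$. We use Lemma \ref{alg}(b) and H\"older's inequality, noting that $\frac1k+\frac\theta2+\frac12=1$ and $k\le t$. The last integral in \eqref{Y} is then at most
\[
c\varepsilon^{-1}\omega_t(G;B_r)\,m^\theta\left(Y+E_\varepsilon(B_r)\right).
\]
Since $m^\theta\le m$, Young's inequality gives $Y\le\eta E_\varepsilon(B_r)+c\eta^{-1}\sigma_{\lambda,\varepsilon}(B_r)m$. Finally, by \eqref{R} we may replace $V_p(Dv)$ by $V_q(Dv)$ at the cost of $c\sigma_0m$.
\end{proof}

The resulting excess estimate needs no smallness of $\omega_{t,\lambda}(p;B_r)$.

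\begin{lemma}\label{excess}
There is $\tau\in\{2^{-j}:j\ge2\}$, depending only on $n,N,\gamma_1,\gamma_2,\nu,L$, such that if $B_r\Subset\Omega$, \eqref{hyp} holds and $\varepsilon\in(0,1]$, then
\begin{equation}\label{exc}
E(U;B_{\tau r})\le\tfrac14E_\varepsilon(B_r)+c\,\sigma_{\lambda,\varepsilon}(B_r)\,m(B_r).
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\omega_{t,\lambda}(p;B_r)<1$, and let $v$ be as in Lemma \ref{comp}. By Lemma \ref{decay} and the triangle inequality,
\[
E(U;B_{\tau r})\le c\tau^\alpha E(U;B_r)+c\tau^{-n/2}\|U-V_q(Dv)\|_{2,B_\rho}.
\]
We fix $\tau$ with $c\tau^\alpha\le1/8$ and then apply \eqref{compest} with $c\tau^{-n/2}\eta\le1/8$. If instead $\omega_{t,\lambda}(p;B_r)=1$, then \eqref{exc} follows from $E(U;B_{\tau r})\le\tau^{-n/2}m(B_r)$.
\end{proof}

Given a ball $B_r(x)\Subset\Omega$, we now write
\begin{equation}\label{chain}
B^j:=B_{\tau^jr}(x),\qquad m_j:=m(B^j),\qquad Z_j:=(U)_{B^j},\qquad \mathcal E_j:=E(U;B^j).
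\end{equation}
Then $m_{j+1}\le\tau^{-n/2}m_j$ and $|Z_{j+1}-Z_j|\le\tau^{-n/2}\mathcal E_j$.

\begin{lemma}\label{growth}
Assume that $\osc_{B^0}p\le\delta_0$. Put $\lambda_j:=1+2\log m_j$ and $\sigma_j:=\sigma_{\lambda_j,1}(B^j)$. Then for every $h\ge0$,
\[
m_h\le c_1m_0\exp\Big(c_1\sum_{j<h}\sigma_j\Big),
\]
where $c_1\ge3$ depends only on $n,N,\gamma_1,\gamma_2,\nu,L$.
\end{lemma}

\begin{proof}
We may assume $m_h\ge3$. Let $l$ be the smallest index such that $m_j\ge3$ for $l\le j\le h$. Either $l=0$ or $m_{l-1}<3$, and in both cases $m_l\le cm_0$.

For $l\le j\le h$ we have $|Z_j|+\mathcal E_j\ge m_j-1\ge2$, hence $(1-|Z_j|)_+\le\mathcal E_j$. So \eqref{exc} with $\varepsilon=1$ gives
\[
\mathcal E_{j+1}\le\tfrac12\mathcal E_j+c\sigma_jm_j .
\]
Summing, we find that $\sum_{j=l}^i\mathcal E_j\le2\mathcal E_l+c\sum_{l\le j<i}\sigma_jm_j$ for $l\le i\le h$. Therefore
\[
m_i\le1+|Z_i|+\mathcal E_i\le1+|Z_l|+c\sum_{j=l}^i\mathcal E_j\le cm_l+c\sum_{l\le j<i}\sigma_jm_j ,
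\]
and Gronwall's inequality completes the proof.
\end{proof}

We can now bound the gradient.

\begin{theorem}[Local boundedness of the gradient]\label{Lip}
Let $r=2^{-i_0}$ and $B_{2r}(x_0)\Subset\Omega$. Assume that $\osc_{B_{2r}(x_0)}p\le\delta_0$ and that, for some $\delta\le1/(4c_1)$,
\[
\sum_{i\ge i_0}\omega_{t,\lambda}(p;B_{2^{-i}}(x))\le\delta\lambda,\qquad
\sum_{i\ge i_0}\left(\omega_t(a;B_{2^{-i}}(x))+\omega_t(G;B_{2^{-i}}(x))\right)\le1
\]
for all $x\in B_r(x_0)$ and $\lambda\ge1$. Then
\[
\operatorname*{ess\,sup}_{B_r(x_0)}|Du|^{p(x)}\le c\left(1+\mint_{B_{2r}(x_0)}|Du|^{p(x)}\,dx\right)^{1+4c_1\delta}.
\]
In particular, $Du$ is locally bounded if $p$ satisfies \eqref{E} and $a,G$ satisfy \eqref{D}.
\end{theorem}

\begin{proof}
Fix $x\in B_r(x_0)$ and use the notation \eqref{chain}. For $J\ge0$, let $M:=\max_{j\le J}m_j$, which is finite, and let $\lambda:=1+2\log M$. Then $\lambda_j\le\lambda$ for $j\le J$. The radii $\tau^jr$ are dyadic, so
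\[
\sum_{j\le J}\sigma_j\le\delta(1+2\log M)+1 .
\]
Lemma \ref{growth} gives $M\le cm_0M^{2c_1\delta}$. Since $2c_1\delta\le1/2$, we obtain $M\le(cm_0)^{1+4c_1\delta}$, independently of $J$. At a Lebesgue point $x$ of $U$ we have $|U(x)|\le\sup_jm_j$, and the estimate follows. Under \eqref{E} and \eqref{D}, the assumptions hold around every point once $i_0$ is large.
\end{proof}

\section{\bf Continuity of the gradient}
\label{sec4}

In this section $p$ satisfies \eqref{E}, and $a$ and $G$ satisfy \eqref{D}. We begin with energy solutions.

\begin{lemma}\label{cont}
If $f=0$, every energy solution belongs to $C^1(\Omega;\mr^N)$.
\end{lemma}

\begin{proof}
Let $K\subset\Omega$ be a closed ball. By Theorem \ref{Lip} and the continuity of $p$, there are a dyadic radius $r$ and a number $M$ such that, for all $x\in K$, the balls in \eqref{chain} satisfy $\osc_{B^0}p\le\delta_0$ and $m_j\le M$. Fix $\lambda=1+2\log M$ and put
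\[
s_j:=\sigma_{\lambda,1}(B^j),\qquad\Sigma_j:=\sup_{x\in K}\sum_{i\ge j}s_i,\qquad\overline{\mathcal E}_j:=\sup_{x\in K}\mathcal E_j\le M .
\]
Then $\Sigma_j\to0$ by \eqref{E} and \eqref{D}. For each $\varepsilon\in(0,1]$, Lemma \ref{excess} gives
\begin{equation}\label{rec}
\mathcal E_{j+1}\le\tfrac14\mathcal E_j+\tfrac14(\varepsilon-|Z_j|)_++c_2M\varepsilon^{-1}s_j .
\end{equation}
Hence $\limsup_j\overline{\mathcal E}_j\le\varepsilon/3$ for every $\varepsilon$, that is, $\overline{\mathcal E}_j\to0$.

Now fix $\varepsilon$, and choose $J$ such that
\[
2\overline{\mathcal E}_j+2c_2M\varepsilon^{-1}\Sigma_j\le\tau^{n/2}\varepsilon\qquad\text{for }j\ge J .
\]
Then $|Z_{j+1}-Z_j|\le\varepsilon$ for $j\ge J$. Moreover, if $J\le j\le h$ and $|Z_i|\ge\varepsilon$ for $j\le i<h$, summing \eqref{rec} gives $\sum_{i=j}^h\mathcal E_i\le\tau^{n/2}\varepsilon$, and so
\begin{equation}\label{run}
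|Z_h-Z_j|\le\varepsilon .
\end{equation}

Let $J\le j<h$ be arbitrary. If $|Z_i|\ge\varepsilon$ for all $i\in[j,h]$, then \eqref{run} holds. Otherwise, let $i_1$ and $i_2$ be the first and last indices in $[j,h]$ with $|Z_i|<\varepsilon$. Applying \eqref{run} on $[j,i_1]$ gives $|Z_j|\le2\varepsilon$. Applying it on $[i_2+1,h]$, when $i_2<h$, gives $|Z_h|\le3\varepsilon$. In all cases $|Z_h-Z_j|\le5\varepsilon$.

Thus the continuous functions $x\mapsto Z_j$ converge uniformly on $K$. Their limit equals $U$ almost everywhere. So $U$ is continuous, and therefore so is $Du=|U|^{2/p(x)-1}U$.
\end{proof}

Since $p(\cdot)$ need not be log-H\"older continuous, the usual density theorem for smooth functions does not apply. The density we need follows from Lemma \ref{cont}.

\begin{lemma}\label{dense}
If $f=0$, every weak solution is an energy solution.
\end{lemma}

\begin{proof}
Let $\varphi$ be admissible in \eqref{weak}. On a sufficiently small ball $B\Subset\Omega$, the numbers $p_-=\inf_Bp$ and $p_+=\sup_Bp$ satisfy $p_+\le np_-/(n-1)$, so that $W^{1,p_-}(B)\subset L^{p_+}(B)$. Using a partition of unity, we may therefore assume that $\varphi$ has compact support in such a ball.

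Choose $G_j\in C_0^\infty(B;\mr^{N\times n})$ converging to $A_p(D\varphi)$ in $L^{p'(\cdot)}(B)$. Let $\varphi_j$ minimize
\[
\int_B\left(\frac{|D\psi|^{p(x)}}{p(x)}-G_j\cdot D\psi\right)dx
\]
among all $\psi\in W_0^{1,1}(B;\mr^N)$ with $D\psi\in L^{p(\cdot)}(B)$. The sequence $D\varphi_j$ is bounded in $L^{p(\cdot)}(B)$. Testing the Euler--Lagrange system with $\varphi_j-\varphi$ and using \eqref{mono}, we get
\[
\int_B|V_p(D\varphi_j)-V_p(D\varphi)|^2\,dx\le c\int_B\left(G_j-A_p(D\varphi)\right)\cdot(D\varphi_j-D\varphi)\,dx\to0 .
\]
By Vitali's theorem $D\varphi_j\to D\varphi$ in $L^{p(\cdot)}(B)$, and hence $\varphi_j\to\varphi$ in $L^{p_+}(B)$.

Each $\varphi_j$ is an energy solution in $B$, with $a=1$ and $G=G_j$. So $\varphi_j\in C^1(B;\mr^N)$ by Lemma \ref{cont}. Take $\chi\in C_0^\infty(B)$ equal to $1$ on the support of $\varphi$. Then $\chi\varphi_j\in C_0^1(B;\mr^N)$ and $D(\chi\varphi_j)\to D\varphi$ in $L^{p(\cdot)}(B)$. A weak solution satisfies \eqref{weak} for each $\chi\varphi_j$, and $aA_p(Du)-G\in L^{p'(\cdot)}(B)$. We may thus pass to the limit.
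\end{proof}

We arrive at the main result.

\begin{theorem}[Continuity of the gradient]\label{main}
Assume \eqref{bounds} and $f\in L^{n,1}_{\loc}(\Omega;\mr^N)$. Suppose that $p$ satisfies \eqref{E}, and that $a$ and $G$ satisfy \eqref{D}. Then every weak solution of \eqref{eq} belongs to $C^1(\Omega;\mr^N)$.

In particular, this holds if each of $p$, $a$ and $G$ is Dini continuous, or has Dini mean oscillation in the sense of Lemma \ref{classes}(a), or has its gradient in $L^{n,1}_{\loc}(\Omega)$.
\end{theorem}

\begin{proof}
Let $B\Subset\Omega$ be a ball, and let $G_f$ be the gradient of the Newtonian potential of $f\chi_B$, so that $f=-\dv G_f$ in $B$. Calder\'on--Zygmund operators are bounded on $L^{n,1}$ by real interpolation, so $DG_f\in L^{n,1}(B)$. By Lemma \ref{classes}, $G+G_f$ satisfies \eqref{D} in $B$. We may therefore assume that $f=0$, and the first assertion follows from Lemmas \ref{dense} and \ref{cont}. The second follows from Lemma \ref{classes}.
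\end{proof}

\section{\bf Optimality of the conditions}
\label{sec5}

We finally show that neither condition in \eqref{new} can be relaxed, even for the scalar homogeneous equation. The example is a variable exponent counterpart of the linear ones in \cite{JMV}. We construct it by means of a subsolution.

\begin{theorem}[Sharpness]\label{sharp}
Let $n\ge2$, and let $\omega:[0,1]\to[0,\infty)$ be continuous, concave and nondecreasing, with $\omega(0)=0$ and $\int_0^1\omega(r)\,dr/r=\infty$. Then there are a ball $B_R=B_R(0)$ and an exponent $p:B_R\to[2,3]$ such that
\[
|p(x)-p(x')|\le c(n)\,\omega(|x-x'|),\qquad Dp\in L^{n,s}(B_R)\ \text{ for all }s>1,
\]
and such that $\dv(|Du|^{p(x)-2}Du)=0$ has a scalar energy solution in $B_R$ that is not Lipschitz continuous in any neighborhood of the origin.
\end{theorem}

\begin{proof}
\emph{Step 1: auxiliary functions.}
For $s\ge1$ let $y_0(s):=\min\{\omega(e^{-s}),1/(2s)\}$. This function is nonincreasing. By Cauchy's condensation test, $\sum_j2^j\omega(e^{-2^j})=\infty$. Hence $\sum_j2^jy_0(2^j)=\infty$, and so $\int_1^\infty y_0\,ds=\infty$.

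Fix a nonnegative $\phi\in C_0^\infty(1,2)$ with integral $1$, and set $y(s):=\int\phi(\sigma)y_0(s\sigma)\,d\sigma$. Then $y$ is smooth and
\[
y_0(2s)\le y(s)\le y_0(s),\qquad s|y'(s)|+s^2|y''(s)|\le cy_0(s).
\]
In particular $\int_1^\infty y\,ds=\infty$ and $|y'|+|y''|\le cs^{-2}$. Define
\[
H(s):=\exp\int_1^s\left(y(\sigma)-\sigma^{-3/2}\right)d\sigma,\qquad g:=yH,\qquad\bar g:=\left(y+s^{-3/2}\right)H .
\]
We have $H\le\sqrt s$ and $g,|H'|\le\bar g$. As $s\to\infty$,
\begin{equation}\label{asy}
H\to\infty,\qquad\bar g\to0,\qquad|H''|+|g'|+|g''|\le cHs^{-2}=o(\bar g).
\end{equation}

\emph{Step 2: the exponent and the subsolution.}
Write $r=|x|$, $s=\log(1/r)$ and $z=x_1/r$. With $c_n:=\frac{n+1}{2n-2}$ and $K_n:=\frac{6c_n+n+1}{2}$, set
\[
p(x):=2+K_ny(s)z^2,\qquad w(x):=e^{H(s)}x_1\left(1-c_ng(s)z^2\right),
\]
and $p(0)=2$, $w(0)=0$.

Then $0\le p-2\le cy_0(s)$ and $|Dp|\le cy_0(s)/r$. Since $y_0(s)\le\omega(r)$ and $\omega(r)/r$ is nonincreasing, we obtain $|p(x)-p(x')|\le c\omega(|x-x'|)$. Indeed, one uses the first bound if $|x|\le2|x-x'|$ and the second otherwise. Since $|Dp|\le c/(r\log(1/r))$, we also obtain the stated Lorentz regularity.

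By \eqref{asy}, as $r\to0$,
\[
Dw=e^H\left(e_1+O(\bar g)\right),\qquad|D^2w|=O\left(e^H\bar g/r\right).
\]
In particular $Dw$ is nonzero in a punctured neighborhood of the origin and is integrable there to every power. In this neighborhood,
\begin{equation}\label{op}
\frac{\dv A_p(Dw)}{|Dw|^{p-2}}=\Delta w+(p-2)\frac{D^2w\,Dw\cdot Dw}{|Dw|^2}+\log|Dw|\;Dp\cdot Dw .
\end{equation}

We evaluate the three terms in $\{x_1>0\}$, writing $Q:=e^Hx_1/r^2>0$. If $P$ is homogeneous of degree one, then $\Delta(F(s)P)=F\Delta P+(F''-nF')P/r^2$. Moreover,
\[
\Delta\left(\frac{x_1^3}{r^2}\right)=\frac{x_1}{r^2}\left(6-2(n+2)z^2\right).
\]
Together with \eqref{asy}, these identities give
\[
\Delta w=Q\left[-nH'+c_ng\left(2(n+2)z^2-6\right)+o(\bar g)\right].
\]
The second term in \eqref{op} is $O(yz^2e^H\bar g/r)=Q\,o(\bar g)$. For the third, we have $\log|Dw|=H+O(\bar g)$ and
\[
Dp=\frac{x_1}{r^2}\left[2K_ny\left(e_1-z\frac xr\right)+O(s^{-2})\right],
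\]
so this term equals $Q\left[2K_ng(1-z^2)+o(\bar g)\right]$.

The constants were chosen so that $c_n(2(n+2)z^2-6)+2K_n(1-z^2)=n+1$ for all $z$. Since $H'=g-s^{-3/2}H$, the right side of \eqref{op} is
\[
Q\left[g+ns^{-3/2}H+o(\bar g)\right]\ge Q\,\bar g\,(1+o(1)).
\]
Hence, for small $R$, we have $2\le p\le3$ in $B_R$ and $\dv A_p(Dw)>0$ in the half ball $\mathcal H:=B_R\cap\{x_1>0\}$.

\emph{Step 3: comparison.}
Let $u$ minimize $\int_{B_R}|Du|^{p(x)}/p(x)\,dx$ in $w+W_0^{1,1}(B_R)$. It is an energy solution. Since $p$ is even in $x_1$ and $w$ is odd, uniqueness shows that $u$ is odd in $x_1$.

Therefore $\varphi:=(w-u)_+\chi_{\mathcal H}$ belongs to $W_0^{1,2}(\mathcal H)$, and $D\varphi\in L^{p(\cdot)}$. Minimality gives $\int A_p(Du)\cdot D\varphi\,dx=0$. As $A_p(Dw)\in L^2$, Step 2 gives $\int A_p(Dw)\cdot D\varphi\,dx\le0$. By \eqref{mono}, $D\varphi=0$, and so $u\ge w$ in $\mathcal H$.

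If $u$ were Lipschitz continuous near the origin, then $u(0)=0$ by oddness, and $w(re_1)\le u(re_1)\le Cr$ for small $r>0$. This is impossible, because $w(re_1)/r=e^H(1-c_ng)\to\infty$ as $r\to0$.
\end{proof}

\end{document}
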